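\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\hh}{\hat h_f}
\newcommand{\Fbar}{\overline F}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Dynamical Canonical Heights and Abelian Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a postcritically finite polynomial of prime power degree over a number field $F$. We bound the canonical height of a wandering point from below by $D^{-1-o(1)}$, where $D$ is its degree over the field generated by the maximal abelian extension of $F$ and all periodic points of $f$. The exponent is optimal, and no hyperbolicity or integrality is assumed. If $f$ is not conjugate to a power map or, up to sign, a Chebyshev polynomial, we also prove the Dynamical Lehmer Conjecture for all points that are solvable by radicals. The main new ingredient is that deep ramification in a cyclic fiber of an iterate forces the monodromy group to be affine.
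\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field and let $f\in F[T]$ have degree $d\ge2$. We write $f^{(n)}$ for the $n$-th iterate and $\hh=\lim_n d^{-n}h\circ f^{(n)}$ for the canonical height, where $h$ is the Weil height. A point $\alpha\in\Fbar$ is \emph{wandering} if its forward orbit is infinite or, equivalently, if $\hh(\alpha)>0$. According to the Dynamical Lehmer Conjecture, Conjecture~3.25 of \cite{Sil}, the product $[F(\alpha):F]\hh(\alpha)$ is bounded away from zero on wandering points.

For the Weil height one expects more: the degree may be taken over the maximal abelian extension $F^{\ab}$. Amoroso and Zannier~\cite{AZ} proved this up to a power of a logarithm. We obtain a dynamical counterpart of their theorem, and begin with a special case.

\begin{theorem}\label{thm:uni}
Let $d\ge2$ be a prime power, $b$ an algebraic integer, $F=\IQ(b)$, and $f=T^d+b$. For every $\epsilon>0$ there is $c>0$ such that all wandering $\alpha\in\Fbar$ satisfy
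\[
\hh(\alpha)\ge \frac{c}{[F^{\ab}(\alpha):F^{\ab}]^{1+\epsilon}}.
\]
\end{theorem}

The general result allows more polynomials and a larger base field. Let $F_f$ be the field obtained by adjoining all periodic points of $f$ to $F^{\ab}$. We call $f$ \emph{postcritically bounded at a place above $p$} if, for some embedding $\Fbar\to\IC_p$, every root of $f'$ has bounded forward orbit. Every postcritically finite polynomial has this property.

\begin{theorem}\label{thm:main}
Let $F$ be a number field and $p$ a prime. Let $f\in F[T]$ have degree $d\ge2$, a power of $p$, and be postcritically bounded at a place above $p$. There is $c=c(F,f)>0$ such that all wandering $\alpha\in\Fbar$ satisfy
\begin{equation}\label{eq:main}
\hh(\alpha)\ge\frac1D\exp\bigl(-c\sqrt{\log(3D)}\bigr),\qquad D=[F_f(\alpha):F_f].
\end{equation}
\end{theorem}

Iterated preimages of a wandering point show that the exponent of $D$ cannot be improved. The case $D=1$ says that $\hh$ is bounded away from zero on the wandering points of $F_f$.

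Let us compare this with earlier work. Habegger and Schmidt, in Theorem~1.2 of \cite{HS}, obtained $\hh(\alpha)\ge c[F(\alpha):F]^{-2}$. They require $f$ to be monic, postcritically finite, and hyperbolic, with integral coefficients and barycenter, and of degree a power of a prime that is unramified in $F$. Mello~\cite{Mello} then proved \eqref{eq:main} with $[F(\alpha):F]$ in place of $D$, for monic integral $f$ that are congruent modulo $p$ to $T^d$ plus a constant. His class of polynomials and ours both contain that of \cite{HS}, and neither contains the other. For the relative degree, Cangini~\cite{Can} proved $\hh(\alpha)\ge c[\IQ^{\ab}(\alpha):\IQ^{\ab}]^{-2}$ when $f=T^2-1$ and $\alpha$ is an algebraic integer. Ferraguti and Pagano~\cite{FP} treated points lying in $F^{\ab}$, for all rational maps.

For certain points we reach the conjectured bound itself. Let $\Psi_d$ be the Chebyshev polynomial with $\Psi_d(u+u^{-1})=u^d+u^{-d}$. We call $f$ \emph{exceptional} if it is $\Fbar$-linearly conjugate to $T^d$ or to $\pm\Psi_d$.

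\begin{theorem}\label{thm:solvable}
Let $F$ and $f$ be as in Theorem~\ref{thm:main}, with $f$ not exceptional, and let $t\ge5$. There is $c=c(F,f,t)>0$ with the following property. Let $\alpha\in\Fbar$ be wandering and suppose
\begin{enumerate}
\item[(i)] that the alternating group $\mathrm{Alt}_t$ is not a subquotient of the Galois group of the normal closure of $F(\alpha)/F$, or
\item[(ii)] that $F(\alpha)/F$ is Galois.
\end{enumerate}
Then $\hh(\alpha)\ge c/[F(\alpha):F]$.
\end{theorem}

Case (i) covers all $\alpha$ that are solvable by radicals over $F$. For the Weil height, case (ii) is due to Amoroso and David~\cite{ADa}. We do not prove the Dynamical Lehmer Conjecture for arbitrary $\alpha$; for $f=T^2$ it is Lehmer's problem. Our method does not handle degrees that are not prime powers, and the constant in Theorem~\ref{thm:main} is not made effective.

We now outline the proof of Theorem~\ref{thm:main}. By work of Epstein~\cite{Eps}, a conjugate of $f$ lifts a power of Frobenius. If most conjugates of $\alpha$ are $p$-adically close to unramified points, then we can apply a twisted form of Mello's one-prime version of Dobrowolski's argument~\cite{Dob}. We try to reach this situation by moving forward along the orbit. Each step multiplies the height by $d$, so the relative degree must drop by $d$ at almost every step. The danger is that the absolute degree drops while the relative degree does not. This does happen for $T^d$, where one can twist by roots of unity.

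For other $f$ we show that it happens only rarely. Otherwise, we find cyclic fibers of a fixed iterate whose different is almost as large as possible. The normalized Lagrange resolvents of such a fiber are almost integral. Equidistribution transfers this property to the generic fiber, where it is invariant under monodromy. Parseval's identity then shows that the monodromy group consists of affine maps, and this makes $f$ exceptional.

Several ingredients have precedents. The use of higher ramification groups goes back to \cite{ADv,AZ}, and the idea of asking only for centrality to \cite{ADZ}. Equidistribution on an auxiliary curve is used in \cite{FP}, in a different way and at a prime not dividing $d$. For Theorem~\ref{thm:solvable} we follow \cite{ADa} in passing to tuples of conjugates.

Section~\ref{sec:close} bounds how close conjugates can be and treats nearly unramified points. Cyclic fibers are excluded in Section~\ref{sec:cyclic}, and the descent along the orbit is carried out in Section~\ref{sec:descent}. Section~\ref{sec:tuples} is needed only for Theorem~\ref{thm:solvable}. The theorems are proved in Section~\ref{sec:proofs} and illustrated in Section~\ref{sec:examples}. The appendix contains the ramification theory that we use.

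\subsection{Notation}\label{sec:notation}

Fix an embedding $\Fbar\subset\IC_p$, and let $v$ be the valuation with $v(p)=1$. It induces a place $\fp$ of $F$. Let $\cO$ be the valuation ring of $F_\fp$, let $q$ be the size of its residue field, and let $\theta\in(0,1]$ be the valuation of a uniformizer. Let $K\subset\IC_p$ be the completion of the maximal unramified extension of $F_\fp$. All finite extensions of $K$ are totally ramified. Put $G=\Gal(\Fbar/F)$ and identify $\Gal(\overline K/K)$ with the inertia group $I\subset G$. Measures and integrals refer to the Haar probability measure on $G$, in the variable $\sigma$.

Put $v^-(x)=\max\{0,-v(x)\}$ and
\[
\delta(x,y)=v(x-y)+v^-(x)+v^-(y)\ge0 .
\]
This is the valuation of the chordal distance. It extends to $\IP^1(\IC_p)$, is invariant under inversion, and satisfies $\delta(x,z)\ge\min\{\delta(x,y),\delta(y,z)\}$. We call $x$ \emph{nearly unramified} if $\delta(x,u)\ge\theta$ for some $u\in\IP^1(K)$.

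In Sections~\ref{sec:close}--\ref{sec:tuples} we assume that $f\in F[T]$ is monic of degree $d\ge2$, a power of $p$, and that
\begin{equation}\label{eq:normal}
f\in T^d+p\cO[T],\qquad f'\in d\cO[T].
\end{equation}
Near infinity we use $f^*(T)=1/f(1/T)$. It has the form $T^d/(1+pR)$ with $R\in\cO[T]$, and its derivative is $T^{2d-2}f'(1/T)/(1+pR)^2$. Hence $f^*$ satisfies \eqref{eq:normal} with $\cO[T]$ replaced by $\cO[T,(1+pR)^{-1}]$.

Fix an iterate $g$ of $f$ whose degree is a power of $q$. Fix also an element $\phi\in G$ of the decomposition group that acts on the residue field by $x\mapsto x^{\deg g}$. We call a Galois extension $\cF/F$ \emph{admissible} if $\phi$ and all elements of $I$ restrict to the center of $\Gal(\cF/F)$. In that case $I$ maps every intermediate field to itself. Moreover, the decomposition group in $\Gal(\cF/F)$ is abelian, since it is procyclic modulo a central subgroup.

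The letter $C$ denotes positive constants that may change from one occurrence to the next, while numbered constants stay fixed. They depend only on the data above, and on the integers $n$ and $t$ when we work in $\IA^n$ or with $\mathrm{Alt}_t$.

\section{Close Conjugates}\label{sec:close}

The following estimate, a variant of Baker's inequality~\cite{Baker}, is used throughout.

\begin{proposition}\label{prop:energy}
Let $Y\subset\Fbar$ consist of $M\ge1$ points of canonical height at most $h$. Then
\begin{equation}\label{eq:energy}
\int\sum_{\substack{y,y'\in Y\\ y\ne y'}}\delta(\sigma y,\sigma y')\le CM\bigl(\log(2M)+Mh\bigr).
\end{equation}
If $Y$ is the set of conjugates of a point $y$ over a finite extension of $F$, then $U(\sigma)=\sum_{y'\in Y\smallsetminus\{y\}}\delta(\sigma y,\sigma y')$ satisfies
\begin{equation}\label{eq:U}
\int U\le C\bigl(\log(2M)+M\hh(y)\bigr).
\end{equation}
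\end{proposition}

\subsection{Interpolation Determinants}

We use the basis of Baker and Rumely~\cite{BR}, as do \cite{HS,Mello}. If $i=\sum_j i_jd^j$ is an expansion in base $d$, put $b_i=\prod_j(f^{(j)})^{i_j}\in\cO[T]$. This polynomial is monic of degree $i$. A \emph{basic polynomial} in $n$ variables is a product $b_{i_1}(X_1)\cdots b_{i_n}(X_n)$.

\begin{lemma}\label{lem:det}
Let $Q_1,\dots,Q_M$ be basic polynomials of degree at most $\nu$, where $\nu\ge1$. Let $P_1,\dots,P_M\in\Fbar^n$ have coordinates $P_{kj}$ of canonical height at most $h$. If $\Delta=\det(Q_i(P_k))\ne0$, then
\[
\int\Bigl(v(\sigma\Delta)+\nu\sum_{k,j}v^-(\sigma P_{kj})\Bigr)\le CM\bigl(\log(2\nu)+\nu h\bigr).
\]
\end{lemma}

\begin{proof}
Let $w$ be a place of $F(P_1,\dots,P_M)$, and let $\lambda_w=\lim_k d^{-k}\log^+|f^{(k)}|_w\ge0$ be the local canonical height. We have $\log^+|x|_w\le\lambda_w(x)+\gamma_w$, where $\gamma_w\ge0$ depends only on the place of $F$ below $w$ and vanishes for almost all of these; see Chapter~3 of \cite{Sil}. Since $\lambda_w\circ f=d\lambda_w$, we get
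\[
\log|b_i(x)|_w\le i\lambda_w(x)+(d-1)(1+\log_d\nu)\gamma_w\qquad(i\le\nu).
\]
Note that $M\le(2\nu)^n$. Expanding the determinant therefore gives
\[
\log|\Delta|_w\le\nu\sum_{k,j}\lambda_w(P_{kj})+\gamma_w'M\log(2\nu),
\]
with constants $\gamma_w'$ of the same kind. We use this at all $w\nmid\fp$ and apply the product formula. For $w\mid\fp$ we have $\lambda_w=\log^+|\cdot|_w$, and the weighted sum over these places is a fixed multiple of the integral over $G$. The lemma follows, because the weighted sum of all $\lambda_w$ is $\hh$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
We may assume $M\ge2$. Apply Lemma~\ref{lem:det} to $b_0,\dots,b_{M-1}$ with $\nu=M-1$. Then $\Delta$ is the Vandermonde determinant of $Y$, and the integrand is half of the one in \eqref{eq:energy}. If $Y$ is a set of conjugates, then by invariance of the measure all $y\in Y$ contribute equally to \eqref{eq:energy}. This gives \eqref{eq:U}.
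\end{proof}

\subsection{Nearly Unramified Points}

\begin{lemma}\label{lem:contract}
Let $x,y\in\IP^1(\IC_p)$ and $\delta_k=\delta(f^{(k)}(x),f^{(k)}(y))$.
\begin{enumerate}
\item[(i)] We have $\delta_k\ge\min\{1,d^k\delta_0\}$. If $\delta_0\ge\theta$, then $\delta_k\ge(k+1)\theta$. If $\delta_k>0$, then $\delta_0>0$.
\item[(ii)] Let $x\in\Fbar$ be nearly unramified and $x_i=\phi^{-i}g^{(i)}(x)$. Then $\delta(x_i,x_j)\ge\theta\min\{i,j\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For integral $x,y$, condition \eqref{eq:normal} gives $f(x)-f(y)\equiv(x-y)^d$ modulo $p(x-y)$. Hence $\delta_1\ge\min\{d\delta_0,\delta_0+1\}$. If neither point is integral, the same follows from $f^*$. In the remaining case $\delta_0=0$. Induction yields the first two claims in (i). The third holds because the reduction of $f$ is injective.

In (ii), choose $u\in\IP^1(K)$ with $\delta(x,u)\ge\theta$. The points $\phi u,g(u)\in\IP^1(K)$ have the same reduction, so $\delta(\phi x,g(x))\ge\theta$. By (i),
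\[
\delta(x_i,x_{i+1})=\delta\bigl(g^{(i)}(\phi x),g^{(i)}(g(x))\bigr)\ge(i+1)\theta .
\]
The ultrametric inequality completes the proof.
\end{proof}

The next two lemmas are relative versions of the cluster argument and the determinant argument of \cite{Mello}.

\begin{lemma}\label{lem:unram}
Let $E/F$ be a finite extension with $\sigma E\subset K$ for all $\sigma\in G$. Let $x\in\Fbar$, $z=f^{(k)}(x)$, $D=[E(z):E]$, and $B=d^k/[E(x):E(z)]$. Outside a set of $\sigma$ of measure at most
\[
C\bigl(\log(2D)+D\hh(z)\bigr)/B,
\]
the point $\sigma z$ is nearly unramified and $[K(\sigma z):K]\le B$.
\end{lemma}

\begin{proof}
Put $e=[K(\sigma z):K]$. As $\sigma E\subset K$, we have $[K(\sigma x):K]\le ed^k/B$. This extension is totally ramified, so $\delta(\sigma x,u)\ge\theta B/(ed^k)$ for some $u\in\IP^1(K)$. Lemma~\ref{lem:contract}(i) gives
\[
\delta(\sigma z,f^{(k)}(u))\ge\theta\min\{1,B/e\}.
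\]
Both conclusions thus hold if $e\le B$. Suppose $e>B$, so that $e\ge2$. The displayed bound also holds for all $K$-conjugates of $\sigma z$. With $U$ formed from the conjugates of $z$ over $E$, we find $U(\sigma)\ge(e-1)\theta B/e\ge\theta B/2$. Now \eqref{eq:U} bounds the measure of these $\sigma$.
\end{proof}

\begin{lemma}\label{lem:dob}
Let $E/F$ be a finite subextension of an admissible extension. Let $z$ be wandering, with $\sigma z$ nearly unramified on a set of measure at least $1/2$. Then $D=[E(z):E]$ satisfies $D\hh(z)\ge\exp(-C\sqrt{\log(3D)})$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of conjugates of $z$ over $E$. The commutators of $\phi$ fix $E$. Hence $\phi^i\sigma\phi^{-i}Z=\sigma Z$ for all $\sigma$ and $i$, and the sets $W_i=\phi^{-i}g^{(i)}(Z)$ satisfy $\sigma W_i=\phi^{-i}g^{(i)}(\sigma Z)$. They are pairwise disjoint, as their heights differ. For $J\ge1$ put $Y=W_J\cup\dots\cup W_{2J}$.

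Let $y=\phi^{-i}g^{(i)}(z')\in Y$ with $z'\in Z$. Then $\sigma y=\phi^{-i}g^{(i)}(x)$, where $x=\phi^i\sigma\phi^{-i}z'\in\sigma Z$. The point $x$ is nearly unramified on a set of measure at least $1/2$. For such $\sigma$, Lemma~\ref{lem:contract}(ii) provides in each of the other $J$ sets $W_j$ a point $y'$ with $\delta(\sigma y,\sigma y')\ge J\theta$. Dividing \eqref{eq:energy} by $\#Y\le2JD$, we obtain
\[
J^2\theta/2\le C\bigl(\log(4JD)+2JD(\deg g)^{2J}\hh(z)\bigr).
\]
Take for $J$ a large constant multiple of $\sqrt{\log(3D)}$, rounded up. Then the logarithmic term is at most half of the left-hand side, and the lemma follows.
\end{proof}

\section{Cyclic Fibers}\label{sec:cyclic}

We write $\fd(L/L')$ for the valuation of the logarithmic different, see Appendix~\ref{app}. It is at most $v([L:L'])$.

\begin{proposition}\label{prop:cyclic}
Suppose $f$ is not exceptional. There is $a\ge1$, depending only on $f$, with the following property. Put $N=d^a$ and suppose $F$ contains the $N$-th roots of unity. Then there is $\eta\in(0,1/4]$ such that no $x\in\Fbar$ satisfies all of the following conditions.
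\begin{enumerate}
\item[(i)] We have $0<\hh(x)\le\eta$.
\item[(ii)] The extension $F(x)/F(f^{(a)}(x))$ is cyclic of degree $N$.
\item[(iii)] We have $\fd\bigl(K(\sigma x)/K(\sigma f^{(a)}(x))\bigr)\ge v(N)-\eta$ on a set of measure at least $1-\eta$.
\end{enumerate}
\end{proposition}

\subsection{Affine Monodromy}

The integer $a$ comes from the next lemma, in which $Y$ is an indeterminate.

\begin{lemma}\label{lem:mono}
Suppose $f$ is not exceptional. There are $a\ge b\ge1$ for which the roots of $f^{(a)}(T)-Y$ cannot be labeled $X_i$, $i\in\IZ/d^a\IZ$, in such a way that
\begin{itemize}
\item their Galois group over $\IC_p(Y)$ acts on the labels by affine maps, and
\item $f^{(a-b)}(X_i)$ depends only on $i$ modulo $d^b$.
\end{itemize}
\end{lemma}

\begin{proof}
We identify the abstract fields $\IC_p$ and $\IC$. For $y\in\IC$, let $o_b(y)$ be the least common multiple of the local degrees of $f^{(b)}$ above $y$. It divides $o_{b+1}(y)$. We first recall why there is $b$ with
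\begin{equation}\label{eq:orbifold}
\sum_{y\in\IC}\bigl(1-1/o_b(y)\bigr)>1.
\end{equation}
Otherwise the set $\Pi$ of finite critical values of all iterates has at most two elements. Note that $f(\Pi)\subset\Pi$. If $\Pi=\{y\}$, then $f-y$ has a single root, which must be $y$. So $f$ is conjugate to $T^d$. If $\#\Pi=2$, we may assume $\Pi=\{\pm2\}$, and all local degrees of all iterates are at most $2$. Then the critical points of $f$ are simple and lie outside $\Pi$. Comparing roots gives $d^2(f(T)^2-4)=(T^2-4)f'(T)^2$. The substitution $T=2\cos\vartheta$ shows that $f=\pm\Psi_d$. Both cases are excluded.

Fix $b$ as in \eqref{eq:orbifold}. Suppose a labeling exists for some $a\ge b$, and put $N=d^a$. The classes modulo $d^b$ correspond to the roots of $f^{(b)}(T)-Y$. So a generator $\mu$ of an inertia group above $y$ has order $o=o_b(y)$ on these classes.

An affine map $i\mapsto ui+u'$ of $\IZ/N\IZ$ has either $0$ or $\gcd(u-1,N)$ fixed points. If it is not the identity modulo $d^b$, then this number is less than $d^b$, as $d$ is a prime power. We apply this to $\mu,\dots,\mu^{o-1}$ and see that $\mu$ has at most $N/o+od^b$ cycles. The Riemann--Hurwitz formula now gives
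\[
N-1\ge\sum_{o_b(y)>1}\bigl(N-N/o_b(y)-o_b(y)d^b\bigr).
\]
By \eqref{eq:orbifold}, this fails for large $a$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cyclic}}

We need the following case of the equidistribution theorem of Chambert-Loir~\cite{CL} and Yuan, Theorem~3.1 of \cite{Yuan}. Let $\mathcal C$ be a smooth, projective, geometrically irreducible curve over a finite extension $F'/F$, and let $Y\colon\mathcal C\to\IP^1$ be non-constant. Let $P_k\in\mathcal C(\Fbar)$ be distinct points with $\hh(Y(P_k))\to0$. Then their Galois orbits over $F'$ equidistribute on the Berkovich curve of $\mathcal C$ over $\IC_p$. As $f$ has good reduction at $\fp$, the limit is the normalized pullback of the Dirac mass at the Gauss point. It gives positive mass to every extension of the Gauss valuation from $\IC_p(Y)$ to $\IC_p(\mathcal C)$.

Take $a$ and $b$ from Lemma~\ref{lem:mono}, and suppose the proposition is false. Then there is a sequence of points $x$ that satisfy (i)--(iii) with $\eta\to0$. For each of them choose a generator $\tau$ of the cyclic group in (ii), and put
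\[
P=\bigl((\tau^ix)_{i\in\IZ/N\IZ},\,f^{(a)}(x)\bigr).
\]
These points lie on the curve defined by the identity $\prod_i(T-X_i)=f^{(a)}(T)-Y$, which is finite over the $Y$-line. After passing to a subsequence, they are distinct smooth points of one geometrically irreducible component. Let $\mathcal C$ be the smooth projective model of this component. Then $\IC_p(\mathcal C)$ is a splitting field of $f^{(a)}(T)-Y$, with roots $X_i$. The extension $F(x)/F(f^{(a-b)}(x))$ has degree $d^{a-b}$, so $\tau^{d^b}$ fixes $f^{(a-b)}(x)$. By Zariski density, the second condition in Lemma~\ref{lem:mono} holds. We will reach a contradiction by verifying the first.

\medskip\noindent\textbf{Step 1: integral resolvents.}
For $\zeta^N=1$ and $j\ge0$ put
\[
S_{\zeta,j}=\frac1N\sum_{i\in\IZ/N\IZ}\zeta^iX_i^j .
\]
By Hilbert's Theorem~90 there is $\gamma\in F(x)^\times$ with $\tau\gamma=\zeta\gamma$. Then $S_{\zeta,j}(P)=\mathrm{Tr}(\gamma x^j)/(N\gamma)$, where $\mathrm{Tr}$ is the trace of the extension in (ii). For $\sigma$ as in (iii), the local degree is $N$ by \eqref{eq:diff}. So the local and global traces agree, and \eqref{eq:diff} gives
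\[
v(\sigma S_{\zeta,j}(P))\ge-jv^-(\sigma x)-\eta .
\]
Since $\int v^-(\sigma x)\le C\hh(x)$, the integral of $\min\{1,v^-(\sigma S_{\zeta,j}(P))\}$ tends to $0$ along our sequence. The same then holds for its average over any fixed open subgroup of $G$. The function $\min\{1,v^-(S_{\zeta,j})\}$ is continuous and non-negative on the Berkovich curve. By equidistribution, $S_{\zeta,j}$ is integral for \emph{every} extension of the Gauss valuation.

\medskip\noindent\textbf{Step 2: duality.}
Fix one such extension, with valuation ring $\mathcal R$. By \eqref{eq:normal}, each $X_i$ lies in $\mathcal R$ and has transcendental residue. Moreover, $(f^{(a)})'/N$ is monic with coefficients in $\cO$. The matrix $(S_{1,j+l})_{0\le j,l<N}$ has entries in $\mathcal R$, and its determinant
\[
\pm\prod_i\frac{(f^{(a)})'(X_i)}{N}
\]
is therefore a unit of $\mathcal R$.

Let $\mu\in\Gal(\IC_p(\mathcal C)/\IC_p(Y))$, write $\mu X_i=X_{\mu(i)}$, and let $\zeta$ have order $N$. By interpolation there are $\beta_l\in\IC_p(\mathcal C)$ with $\zeta^{\mu(i)}=\sum_{l<N}\beta_lX_i^l$ for all $i$. Then
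\[
\sum_{l<N}\beta_lS_{1,j+l}=\frac1N\sum_i\zeta^{\mu(i)}X_i^j=\mu^{-1}(S_{\zeta,j}).
\]
The right-hand side lies in $\mathcal R$ by Step~1. Hence all $\beta_l$ lie in $\mathcal R$.

\medskip\noindent\textbf{Step 3: Parseval's identity.}
For $u\in\IZ/N\IZ$ we deduce
\[
c_u=\frac1N\sum_i\zeta^{\mu(i)-ui}=\sum_{l<N}\beta_lS_{\zeta^{-u},l}\in\mathcal R .
\]
Now $c_u\in N^{-1}\IZ[\zeta]$, and $\IQ(\zeta)$ has only one prime above $p$. So $c_u$ is an algebraic integer. In every complex embedding we have $\sum_u|c_u|^2=1$. A non-zero $c_u$ has norm at least $1$ in absolute value, and hence has modulus $1$ in every embedding. Thus exactly one $c_u$ is non-zero. Fourier inversion gives $\mu(i)=ui+\mu(0)$. This contradicts Lemma~\ref{lem:mono}. \qed

\section{Descent along the Orbit}\label{sec:descent}

In this section $f$ is not exceptional, $F$, $a$, $N$, and $\eta$ are as in Proposition~\ref{prop:cyclic}, and $\cF/F$ is admissible. For $x\in\Fbar$ put
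\[
E_x=F(x)\cap\cF,\qquad D(x)=[\cF(x):\cF]=[F(x):E_x],\qquad m(x)=D(x)\hh(x).
\]
Note that $m(x)\le m(f(x))\le dm(x)$. We show that $m$ hardly grows along an orbit as long as $E_x$ stays highly ramified.

\begin{proposition}\label{prop:descent}
There are $c_1\in(0,\eta]$ and $C_1\ge1$ with the following property. Let $x$ be wandering, $y=f^{(k)}(x)$, and $\ell\ge\log(3D(y))$. If
\begin{equation}\label{eq:deschyp}
m(y)\le c_1\quad\text{and}\quad[KE_y:K]>(2\ell)^{C_1},
\end{equation}
then $m(y)\le(2\ell)^{C_1}m(x)$.
\end{proposition}

\subsection{Bounding the Different from Below}

We compute differents with K\"ahler differentials, in the manner of Fontaine~\cite{Fon}.

\begin{lemma}\label{lem:different}
Assume \eqref{eq:deschyp} with $c_1$ small enough and $C_1$ large enough. There is a set $\Omega\subset G$ of measure at least $1-\eta/2$ on which
\[
\fd\bigl(K(\sigma x)/K(\sigma y)\bigr)\ge kv(d)-C\log(2\ell).
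\]
Here $C$ does not depend on $C_1$.
\end{lemma}

\begin{proof}
Write $E=E_y$ and $K_1=KE$. Since $I$ is central in $\Gal(\cF/F)$, we have $K\sigma(E)=K_1$ for all $\sigma$. The group $\Gamma=\Gal(K_1/K)$ acts faithfully on $E$ and on $\sigma E$, and the two actions commute with $\sigma$. Lemma~\ref{lem:abelian} applies to $K_1$, as $F_\fp E/F_\fp$ is abelian.

Let $R=C_2\ell$, with $C_2$ to be chosen, and let $s$ be the least integer with $p^s\ge qR/\theta$. Once $C_2$ is fixed we have $s+2\le C\log(2\ell)$. For large $C_1$ we may thus assume $\#\Gamma\ge q^{2(s+1)/\theta}\ge R$. Lemma~\ref{lem:abelian} then shows that
\begin{equation}\label{eq:bigdiff}
v(\fD_{K_1/K})\ge s+1 .
\end{equation}
It also provides a subgroup $H\subset\Gamma$ with $R\le\#H\le qR$ such that
\begin{equation}\label{eq:H}
v(\tau u-u)\ge p^{-s}\qquad(\tau\in H,\ u\in\cO_{K_1}).
\end{equation}
Form $U$ from the $D(y)\#H$ conjugates of $y$ over $E^H$. If $C_2$ is large and $c_1$ is small, then \eqref{eq:U} gives
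\[
\int U\le C\bigl(\ell+\log(qR)+qRc_1\bigr)\le\eta(R-1)/2 .
\]
So $\Omega=\{\sigma:U(\sigma)<R-1\}$ has measure at least $1-\eta/2$.

Fix $\sigma\in\Omega$. Let $\varpi$ and $\varpi'$ be uniformizers of $L=K(\sigma x)$ and $L'=K(\sigma y)\supset K_1$. Put $(\xi,\xi')=(\sigma x,\sigma y)$ if $\sigma x$ is integral, and take the inverses otherwise. Write $\xi'=Q(\varpi')$, where $Q=\sum_ja_jT^j\in\cO_K[T]$ has degree less than $[L':K]$.

\medskip\noindent\textbf{Claim:} We have $v(Q'(\varpi'))<s+1$.

Suppose not. The non-zero terms of $Q'(\varpi')$ have distinct valuations. So $v(a_j\varpi'^j)\ge1$ whenever $p^s\nmid j$. Hence every $K$-embedding $\rho$ of $L'$ satisfies
\[
\delta(\rho\sigma y,\sigma y)=v(\rho\xi'-\xi')\ge\min\{1,p^sv(\rho\varpi'-\varpi')\}.
\]
Let $A$ be the minimal polynomial of $\varpi'$ over $K_1$, and let $\tau\in H\smallsetminus\{1\}$. Summing over the $\rho$ that extend $\tau$, we get from \eqref{eq:H}
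\[
\sum_\rho v(\rho\varpi'-\varpi')=v\bigl((\tau A-A)(\varpi')\bigr)\ge p^{-s}.
\]
Therefore $\sum_\rho\delta(\rho\sigma y,\sigma y)\ge1$. As $\tau$ and $\rho$ vary, the points $\rho\sigma y$ are distinct conjugates of $\sigma y$ over $\sigma(E^H)$, and none equals $\sigma y$. So $U(\sigma)\ge\#H-1\ge R-1$. This contradiction proves the claim.

\medskip
The module of differentials of $\cO_L$ over $\cO_K$ is generated by $\dd\varpi$ and has annihilator $\fD_{L/K}$. Its quotient by $\dd\varpi'$ has annihilator $\fD_{L/L'}$, which is strictly larger by \eqref{eq:bigdiff}. So $\dd\varpi'=u\,\dd\varpi$ with $v(u)=v(\fD_{L/L'})$. By the claim and \eqref{eq:bigdiff}, the differential $\dd\xi'=Q'(\varpi')u\,\dd\varpi$ is non-zero. On the other hand, it is divisible by $d^k$, by the chain rule and \eqref{eq:normal} for $f$ or $f^*$. Hence $v(Q'(\varpi'))+v(u)\ge kv(d)$. We conclude that $\fd(L/L')\ge v(u)-1\ge kv(d)-s-2$.
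\end{proof}

\subsection{Proof of Proposition~\ref{prop:descent}}

Put $x_i=f^{(i)}(x)$, $L_i=F(x_i)$, and $E_i=E_{x_i}$. For $0\le i\le j\le k$ consider the defect
\[
\epsilon_{ij}(\sigma)=(j-i)v(d)-\fd\bigl(K(\sigma x_i)/K(\sigma x_j)\bigr).
\]
It is non-negative by \eqref{eq:diff}, and additive over adjacent intervals. Lemma~\ref{lem:different} gives $\int_\Omega\epsilon_{0k}\le C\log(2\ell)$.

Call $[i,j]$ \emph{good} if $\int_\Omega\epsilon_{ij}\le\eta^2/2$. Cut $[0,k]$ from left to right into maximal good intervals, taking an interval of length $1$ whenever none is available. The union of two consecutive pieces is never good. So there are at most $C\log(2\ell)$ pieces. Over a piece of length $1$, the value of $m$ grows at most by a factor $d$. It remains to show that $m(x_j)\le Nm(x_i)$ if $[i,j]$ is good; the proposition then follows for $C_1$ large.

So let $[i,j]$ be good. Then $\epsilon_{ij}\le\eta$ on a set of measure at least $1-\eta$. Fix $\sigma$ in this set. By \eqref{eq:diff}, the degree $[K(\sigma x_i):K(\sigma x_j)]$ is divisible by $d^{j-i}$. Hence both it and $[L_i:L_j]$ equal $d^{j-i}$. Thus the map $M\mapsto K\sigma(M)$ on intermediate fields of $L_i/L_j$ preserves degrees, and it clearly preserves composita. Lemma~\ref{lem:chain} now shows that the intermediate fields of $L_i/L_j$ form a chain.

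Take $M=L_jE_i$. The fields $L_j$ and $\cF$ are linearly disjoint over $E_j$, so
\[
[M:L_j]=[E_i:E_j]=m(x_j)/m(x_i).
\]
Since degrees are preserved, all embeddings of $\sigma M$ over $\sigma L_j$ are induced by $I$. They map $\sigma E_i\subset\cF$ to itself. Hence $M/L_j$ is Galois. Its subgroups form a chain, so its group is cyclic.

Suppose $[M:L_j]\ge N$. Then $j-a\ge i$ and $L_{j-a}\subset M$. So $L_{j-a}/L_j$ is cyclic of degree $N$. Moreover, $\epsilon_{j-a,j}\le\epsilon_{ij}$ and $\hh(x_{j-a})\le m(y)\le\eta$. Thus $x_{j-a}$ contradicts Proposition~\ref{prop:cyclic}. \qed

\section{Tuples of Small Points}\label{sec:tuples}

Let $n\ge1$ and let $\Phi=(g,\dots,g)$ act on $\IA^n$.

\begin{proposition}\label{prop:tuples}
Let $\Lambda$ be sufficiently large, and let $P=(z_1,\dots,z_n)\in\Fbar^n$ satisfy $[F(P):F]\le\Lambda^n$ and $\hh(z_i)\le\Lambda^{-2}$ for all $i$. Suppose that $v(\sigma z_i)\ge0$ for all $\sigma$ and $i$, and that $\sigma z_1,\dots,\sigma z_n$ are all nearly unramified on a set of measure at least $1/2$. Then some $\Phi^{(j)}(P)$ lies on a proper irreducible $\Phi$-periodic subvariety of $\IA^n_{\Fbar}$.
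\end{proposition}

For $W\subset\IA^n$ closed and defined over $F$, let $\cH(W,\nu)$ be the dimension of the space of polynomials of degree at most $\nu$ restricted to $W$. Let $J$ be the least integer with $(\deg g)^J\ge\Lambda^{1/2}$, and let $Z_j$ be the set of $F$-conjugates of $\Phi^{(J+j)}(P)$.

\begin{lemma}\label{lem:hilbert}
There is an integer $C_3$ with the following property. Let $Y=Z_0\cup\dots\cup Z_k$ with $(\deg g)^{k+1}\le\Lambda^{1/4}$. Then $\cH(Y,\nu)\le C_3\cH(Z_l,\nu)$ for all $l\ge0$ and $1\le\nu\le\Lambda^{5/4}$.
\end{lemma}

\begin{proof}
Let $M=\cH(Y,\nu)$. Choose $M$ basic polynomials $Q_i$ of degree at most $\nu$ and $M$ points $y\in Y$ with $\Delta=\det(Q_i(y))\ne0$. All coordinates have height at most $\Lambda^{-5/4}$. So Lemma~\ref{lem:det} gives $\int v(\sigma\Delta)\le CMJ$.

Let $M(\sigma)$ count the chosen $y$ for which $\sigma y=y^*+u$, where $y^*\in Z_l$ and all coordinates of $u$ have valuation at least $J\theta$. Each $y$ is counted on a set of measure at least $1/2$. Indeed, write $\sigma y=\Phi^{(J+j)}(P')$ with $P'$ conjugate to $P$. If the coordinates of $P'$ are nearly unramified, then $y^*=\phi^{j-l}\Phi^{(J+l)}(P')$ works by Lemma~\ref{lem:contract}(ii).

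Let $\kappa\ge1$ be an integer. For a counted $y$, Taylor's formula shows that the column $(Q_i(\sigma y))_i$ agrees, up to terms of valuation at least $\kappa J\theta$, with the integral column
\[
\sum_{|\beta|<\kappa}u^\beta\bigl(\partial^\beta Q_i(y^*)/\beta!\bigr)_i .
\]
For fixed $\beta$, the vectors $(\partial^\beta Q_i(y^*))_i$ with $y^*\in Z_l$ span a space of dimension at most $\cH(Z_l,\nu)$. So all the approximating columns lie in a space of dimension at most $\kappa^n\cH(Z_l,\nu)$. By multilinearity,
\[
v(\sigma\Delta)\ge\kappa J\theta\bigl(M(\sigma)-\kappa^n\cH(Z_l,\nu)\bigr).
\]
Integrating yields $\kappa\theta(M/2-\kappa^n\cH(Z_l,\nu))\le CM$. We take $\kappa=\lceil4C/\theta\rceil$ and $C_3=4\kappa^n$.
\end{proof}

The rest of the argument adapts a method of Amoroso and Viada~\cite{AV}. If $W$ is reduced of pure dimension $r$, then by Chardin~\cite{Cha}
\begin{equation}\label{eq:chardin}
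\cH(W,\nu)\le\binom{\nu+r}{r}\deg W .
\end{equation}
Suppose in addition that $W$ is a union of components of a set defined by equations of degree at most $\nu_*$, and let $\nu>\nu'=(n-r)(\nu_*-1)$. By Chardin and Philippon, Corollaire~3 of \cite{CP},
\begin{equation}\label{eq:CP}
\cH(W,\nu)\ge\binom{\nu-\nu'+r}{r}\deg W .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:tuples}]
Put $s=2^nC_3$ and $Y_i=Z_0\cup\dots\cup Z_{(n-i)s}$ for $0\le i\le n$. As $\#Y_0\le(ns+1)\Lambda^n$, a non-zero polynomial over $F$ of some degree $\nu_0\le C\Lambda$ vanishes on $Y_0$. Put $\nu_i=(2n(\deg g)^s)^i\nu_0$. Since $\Lambda$ is large, Lemma~\ref{lem:hilbert} applies to $Y_0$ and all $\nu\le\nu_n$.

Let $V_i$ be the common zero set of the polynomials over $F$ of degree at most $\nu_i$ that vanish on $Y_i$. By composing with $\Phi^{(j)}$ we see the following for $i<n$ and $0\le j\le s$.
\begin{itemize}
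\item[$(*)$] A polynomial over $F$ of degree at most $2n\nu_i$ that vanishes on $Y_i$ also vanishes on $\Phi^{(j)}(V_{i+1})$.
\end{itemize}
Let $r_i$ be the largest dimension of a component of $V_i$ that meets $Y_i$. Then $n>r_0\ge\dots\ge r_n\ge0$. So $r_i=r_{i+1}=r$ for some $i$. Choose an $F$-irreducible component $W$ of $V_{i+1}$ of dimension $r$ that contains some $Z_l$ with $l\le(n-i-1)s$. For $0\le j\le s$, the set $W_j=\Phi^{(j)}(W)$ is $F$-irreducible of dimension $r$, lies in $V_i$, and contains $Z_{l+j}\subset Y_i$. Hence it is a component of $V_i$.

Suppose $W_0,\dots,W_s$ are distinct, and let $W_j$ have the least degree among them. With $\nu=2n\nu_i$, we use \eqref{eq:CP}, $(*)$, Lemma~\ref{lem:hilbert}, and \eqref{eq:chardin} to get
\begin{align*}
\frac{s+1}{2^r}\binom{\nu+r}{r}\deg W_j&\le\cH(W_0\cup\dots\cup W_s,\nu)\le\cH(Y_i,\nu)\\
&\le C_3\cH(Z_{l+j},\nu)\le C_3\binom{\nu+r}{r}\deg W_j .
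\end{align*}
This contradicts the choice of $s$. So $W_j=W_{j'}$ for some $j<j'$. Then $\Phi^{(j'-j)}$ permutes the geometric components of $W_j$, and one of them contains an iterate of $P$.
\end{proof}

\section{Proof of Main Results}\label{sec:proofs}

We begin with a normalization due to Epstein~\cite{Eps}, and include the short proof.

\begin{lemma}\label{lem:epstein}
Let $f$ be as in Theorem~\ref{thm:main}. Over a finite extension of $F$, it is linearly conjugate to a monic polynomial that satisfies \eqref{eq:normal}.
\end{lemma}

\begin{proof}
We may assume that $f$ is monic and $f(0)=0$. For $0<k<d$, the coefficient of $T^k$ is $\pm(d/k)s_{d-k}$, where $s_j$ is the $j$-th elementary symmetric function of the critical points. Here $v(d/k)\ge1$. Let $R$ be the largest $p$-adic absolute value of a critical point. If $R>1$, then $|f(x)|_p=|x|_p^d$ whenever $|x|_p\ge R$, and a critical orbit is unbounded. So $R\le1$, which implies \eqref{eq:normal}.
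\end{proof}

Enlarging $F$, and then conjugating $f$ and $\alpha$ over the new field, preserves the canonical height and our hypotheses. It does not increase $[F(\alpha):F]$ or $[F_f(\alpha):F_f]$. We use this freely.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $f=T^d$ or $f=\pm\Psi_d$. Then $F_f=F^{\ab}$, and $\hh(u)=h(u)$ or $\hh(u+u^{-1})=2h(u)$, respectively. By Theorem~1.1 of \cite{AZ}, every $u\ne0$ of degree $D$ over $F^{\ab}$ that is not a root of unity satisfies $h(u)\ge c(F)D^{-1}(\log 2D)^{-13}$. This implies \eqref{eq:main}.

Now let $f$ be non-exceptional. We may assume \eqref{eq:normal} and that $F$ contains the $N$-th roots of unity. We claim that $\cF=F_f$ is admissible. The polynomial $f^{(k)}-T$ reduces to the separable polynomial $T^{d^k}-T$. So the periodic points lie in $K$ and have pairwise distinct reductions. Thus $I$ fixes them, and $\phi x=g(x)$ for every periodic $x$. Both actions commute with $G$, and the claim follows.

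Let $\ell=\log(3D)$, $m=D\hh(\alpha)$, and $B_1=(2\ell)^{C_1}$. Let $C_4$ be a large constant. Any fixed power of $2\ell$ is at most $\exp(C\sqrt\ell)$. So we may assume
\begin{equation}\label{eq:msmall}
d^2C_4\ell B_1^2m\le c_1 .
\end{equation}
Along the orbit of $\alpha$, the function $m(\cdot)$ tends to infinity and grows at most by a factor $d$ per step. So some iterate $y$ of $\alpha$ satisfies $B_1m<m(y)\le dB_1m$. Proposition~\ref{prop:descent} forces $[KE_y:K]\le B_1$. Let $E$ be the fixed field of $I$ in $E_y$. Then $[E(y):E]\le B_1D(y)$. By centrality, $\sigma E\subset K$ for all $\sigma$.

In the same way we find $z=f^{(k)}(y)$ for which $B=d^k/[E(y):E(z)]$ lies in $[C_4\ell,dC_4\ell]$. The degree $D'=[E(z):E]$ is at most $B_1D$. So $\log(3D')\le C\ell$, with $C$ independent of $C_4$. Moreover,
\begin{equation}\label{eq:mz}
D'\hh(z)=B[E(y):E]\hh(y)\le d^2C_4\ell B_1^2m ,
\end{equation}
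which is at most $1$ by \eqref{eq:msmall}. As $C_4$ is large, Lemma~\ref{lem:unram} shows that $\sigma z$ is nearly unramified on a set of measure at least $1/2$. Lemma~\ref{lem:dob} gives $D'\hh(z)\ge\exp(-C\sqrt\ell)$. Together with \eqref{eq:mz}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uni}]
The critical orbit consists of algebraic integers, so Theorem~\ref{thm:main} applies.
\end{proof}

For Theorem~\ref{thm:solvable} we quote two further results.

The first is due to Medvedev and Scanlon~\cite{MS}; see Theorem~2.2 and Proposition~2.3 of \cite{Ngu}. If $f$ is not exceptional, then on any proper irreducible periodic subvariety of $\IA^n$ for $(f,\dots,f)$, either some coordinate is a constant periodic point, or $X_j=Q(X_i)$ for some $i\ne j$ and some polynomial $Q$ that commutes with an iterate of $f$. Furthermore, the polynomials of degree $1$ that commute with an iterate of $f$ form a finite group $\Sigma$.

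The second is the theorem of Babai, Cameron, and P\'alfy~\cite{BCP}, combined with the classification of finite simple groups. There is an integer $A=A(t)\ge2$ such that a primitive permutation group of degree $D$ without subquotient $\mathrm{Alt}_t$ has order at most $D^{A-1}$.

\begin{lemma}\label{lem:group}
Let $\Gamma$ be a transitive permutation group of degree $D\ge r\ge2$ without subquotient $\mathrm{Alt}_t$. There are $r$ points whose pointwise stabilizer has index at most $r^rD^A$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be minimal among the blocks with at least $r$ points, and let $\mathcal B'\subsetneq\mathcal B$ be a maximal block. The stabilizer of $\mathcal B$ has index at most $D$ and acts primitively on the translates of $\mathcal B'$ inside $\mathcal B$. So the kernel of this action has index at most $D^A$ in $\Gamma$. Its orbits in $\mathcal B$ have fewer than $r$ points. Hence any $r$ points of $\mathcal B$ will do.
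\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
We may assume \eqref{eq:normal}, and we choose the iterate $g$ so that it commutes with $\Sigma$. Put $n=3A$. Suppose that $m=[F(\alpha):F]\hh(\alpha)$ is smaller than a suitable positive constant; we will derive a contradiction. First, $\alpha$ is integral above $\fp$, since otherwise $[F(\alpha):\IQ]\hh(\alpha)\ge\log p$.

\medskip\noindent\textbf{Step 1: a nearly unramified iterate.}
Let $C_5$ be a large constant. Take the least $k$ for which $z=f^{(k)}(\alpha)$, $D=[F(z):F]$, and $B=d^k/[F(\alpha):F(z)]$ satisfy $B\ge C_5\log(3D)$. By minimality,
\[
B\le dC_5\log(3dD),\qquad D\hh(z)=Bm .
\]
We apply Lemma~\ref{lem:unram} with $E=F$. Outside a set of measure $C(1/C_5+m)\le1/(2n)$, the point $\sigma z$ is nearly unramified and $[K(\sigma z):K]\le B$. The same holds for each conjugate of $z$. By Northcott's Theorem, $D$ is as large as we please if $m$ is small enough. In particular, $\hh(z)\le D^{-4/5}$.

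\medskip\noindent\textbf{Step 2: few conjugates are related.}
Lemma~\ref{lem:contract}(i) and \eqref{eq:energy} with $M=2$ provide a constant $J_0$ with the following property.
\begin{itemize}
\item[$(**)$] If $x,x'$ have canonical height at most $d^{-J_0}$ and $\delta(\sigma x,\sigma x')\ge\theta$ on a set of measure at least $1/2$, then $f^{(J_0)}(x)=f^{(J_0)}(x')$.
\end{itemize}
We may assume $\hh(z)\le d^{-J_0}$. Let $z',z''$ be conjugates of $z$ with the same image under some iterate of $f$. Then $\delta(\sigma z',\sigma z'')$ is always positive, and it is at least $\theta$ when both points are nearly unramified. So $f^{(J_0)}(z')=f^{(J_0)}(z'')$.

Call two conjugates $z',z''$ \emph{related} if $g^{(j)}(z'')=g^{(j)}(Q(z'))$ for some $j\ge0$ and $Q\in\Sigma$. This is an equivalence relation, and its classes have at most $d^{J_0}\#\Sigma$ elements. So any $r=nd^{J_0}\#\Sigma$ conjugates contain $n$ that are pairwise unrelated.

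\medskip\noindent\textbf{Step 3: a tuple of small degree.}
We claim that there is a tuple $P=(z_1,\dots,z_n)$ of pairwise unrelated conjugates of $z$ with $[F(P):F]\le CD^A$. In case (i) this follows from Lemma~\ref{lem:group}.

In case (ii) any tuple will do. Let $e=[K(\alpha):K]$, and let $j\ge0$ be minimal with $d^j\ge e$. Let $\alpha'$ be a conjugate of $\alpha$ over $F(z)$. For all $\sigma$, the points $\sigma\alpha$ and $\sigma\alpha'$ lie in $K(\alpha)$ and have the same reduction. So $\delta(\sigma\alpha,\sigma\alpha')\ge\theta/e$. If $j\le k$, then $(**)$ applies to $f^{(j)}(\alpha)$ and $f^{(j)}(\alpha')$ and gives $f^{(j+J_0)}(\alpha)=f^{(j+J_0)}(\alpha')$. If $j>k$, this equality is trivial. Hence $[F(\alpha):F(z)]\le d^{J_0+1}e$. By Step~1, some $\sigma$ satisfies $[K(\sigma P):K]\le B^n$, and so $[F(\alpha):F(P)]\ge e/B^n$. We conclude that $[F(P):F]\le d^{J_0+1}B^nD\le CD^2$.

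\medskip\noindent\textbf{Step 4: conclusion.}
Proposition~\ref{prop:tuples} applies to $P$ with $\Lambda=D^{2/5}$. The $z_i$ are wandering. So the theorem of Medvedev and Scanlon gives $g^{(j)}(z_l)=Q(g^{(j)}(z_i))$ for some $j$, some $i\ne l$, and some $Q$ that commutes with an iterate of $f$. We have $\hh\circ Q=(\deg Q)\hh$ and $\hh(z_i)=\hh(z_l)>0$. Thus $Q\in\Sigma$, and $z_i$ and $z_l$ are related. This is a contradiction.
\end{proof}

\section{Examples}\label{sec:examples}

For $f=T^2-1$, Theorem~\ref{thm:uni} lowers the exponent $2$ of \cite{Can} to $1+\epsilon$ and allows non-integral points. For non-exceptional $f$, the field $F_f$ is not contained in the maximal abelian extension of any number field. Indeed, by \cite{FP} such an extension contains only finitely many periodic points.

Ingram's postcritically finite cubic $T^3-\frac32T^2$, see \cite{Ing} and Section~7 of \cite{HS}, is not hyperbolic and does not have potentially good reduction above $2$. It is therefore outside the scope of the theorems in \cite{HS,Mello}. Theorems~\ref{thm:main} and~\ref{thm:solvable} apply to it with $p=3$.

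Finally, let $f=T^d+b$ be as in Theorem~\ref{thm:uni}, and let $\beta\in F$ be wandering. A root $\alpha$ of $f^{(k)}-\beta$ is solvable by radicals over $F$, and
\[
\hh(\alpha)=d^{-k}\hh(\beta)\le\frac{\hh(\beta)}{[F(\alpha):F]}\le\frac{\hh(\beta)}{[F_f(\alpha):F_f]} .
\]
So Theorem~\ref{thm:solvable}(i) is sharp up to the constant, and the exponent in Theorem~\ref{thm:main} is optimal.

\appendix
\section{Some Facts about Ramification}\label{app}

Let $L\supset L'$ be finite extensions of $K$, with uniformizers $\varpi$ and $\varpi'$ and different $\fD_{L/L'}$. Put
\[
\fd(L/L')=v(\fD_{L/L'})+v(\varpi)-v(\varpi').
\]
This quantity is additive in towers. The standard bounds for the different and its description by the trace, see Sections~III.3 and~III.6 of \cite{Serre}, read
\begin{equation}\label{eq:diff}
0\le\fd(L/L')\le v([L:L']),\qquad v(\mathrm{Tr}_{L/L'}\,y)\ge v(y)+\fd(L/L')\quad(y\in L).
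\end{equation}

\begin{lemma}\label{lem:chain}
If $[L:L']=p^n$ and $\fd(L/L')\ge n-1/4$, then the intermediate fields of $L/L'$ are totally ordered by inclusion.
\end{lemma}

\begin{proof}
Let $M$ be an intermediate field with $[L:M]=p^i$ and $i\ge1$. By additivity and \eqref{eq:diff}, we have $\fd(L/M)\ge i-1/4$. Let $A=\sum_la_lT^l$ be the minimal polynomial of $\varpi$ over $M$, and put
\[
R_M=\varpi^{-p^i}A(\varpi+\varpi T)=\sum_{j=1}^{p^i}r_jT^j,\qquad r_j=\sum_{l=j}^{p^i}\binom lja_l\varpi^{l-p^i}.
\]
The non-zero terms in $r_j$ have distinct valuations. Moreover, $v(r_1)=\fd(L/M)$ and $v(\binom lj)\ge v(l)-v(j)$, with equality for $l=p^i$. Hence
\begin{equation}\label{eq:rj}
i-v(j)-\tfrac14\le v(r_j)\le i-v(j).
\end{equation}
Put $\lambda_i=\frac34(p^i-p^{i-1})^{-1}$. For $j<p^i$ we get
\[
v(r_j)\ge\tfrac34(i-v(j))\ge(p^i-p^{v(j)})\lambda_i\ge(p^i-j)\lambda_i .
\]
So all $p^i$ roots of the monic polynomial $R_M$ have valuation at least $\lambda_i$.

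Now write $R_{L'}=\sum_jr'_jT^j$. For $j>p^i$, the bounds \eqref{eq:rj} for $L'$ give
\[
v(r_j')+j\lambda_i-v(r'_{p^i})-p^i\lambda_i\ge i-v(j)-\tfrac14+(j-p^i)\lambda_i .
\]
The right-hand side is positive. This is clear if $v(j)<i$. If $v(j)=i$, the last term is at least $3/4$. If $v(j)>i$, it is at least $\frac32(v(j)-i)$. By the Newton polygon, at most $p^i$ roots of $R_{L'}$ have valuation at least $\lambda_i$.

Therefore an $L'$-embedding $\rho$ of $L$ fixes $M$ if and only if $v(\rho\varpi/\varpi-1)\ge\lambda_i$. These sets of embeddings are nested, and hence so are the fields.
\end{proof}

\begin{lemma}\label{lem:abelian}
Let $K_1$ be the compositum of $K$ and a finite abelian extension of $F_\fp$, and let $\Gamma=\Gal(K_1/K)$. There are subgroups $\Gamma=\Gamma^0\supset\Gamma^1\supset\cdots$, eventually trivial, such that $[\Gamma^j:\Gamma^{j+1}]\le q$ and
\[
v(\tau u-u)\ge\theta/\#\Gamma^j\qquad(\tau\in\Gamma^j,\ u\in\cO_{K_1}).
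\]
Moreover, $v(\fD_{K_1/K})\ge\frac\theta2\log_q\#\Gamma$.
\end{lemma}

\begin{proof}
Take the ramification groups in the upper numbering; see Chapters~IV and~XV of \cite{Serre}. By local class field theory, $\Gamma^j$ is the image of the $j$-th unit group of $F_\fp$. This bounds the indices. Let $\psi$ be the Herbrand function. For $\tau\in\Gamma^j$ we have $v(\tau u-u)\ge(\psi(j)+1)\theta/\#\Gamma$. By the Hasse--Arf Theorem, $\psi(j)=\sum_{i=1}^j[\Gamma:\Gamma^i]$. So $\psi(j)+1\ge[\Gamma:\Gamma^j]$, which gives the displayed bound. Finally, if $\varpi$ is a uniformizer of $K_1$, then
\[
v(\fD_{K_1/K})=\sum_{\tau\ne1}v(\tau\varpi-\varpi)\ge\theta\sum_{j\ge0}\bigl(1-\#\Gamma^{j+1}/\#\Gamma^j\bigr).
\]
At least $\log_q\#\Gamma$ terms of the last sum are non-zero, and each of these is at least $1/2$.
\end{proof}

\end{document}
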